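\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[english]{babel}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{quest}[theorem]{Question}
\newtheorem{rek}{Remark}
\numberwithin{equation}{section}

\title{Non-mean-field exponents for continuum directed percolation in dimension $2+1$ \emph{via} isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that critical directed percolation on Poisson points in dimension $2+1$ survives for $n$ generations with probability at least $cn^{-1+a}$, for some $a>0$. It follows that its survival, susceptibility and volume exponents all differ from their mean-field values.
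\end{abstract}

\section*{Introduction}
Place an independent Poisson point process of intensity $\lambda$ on each plane $\mathbb R^2\times\{t\}$, $t\in\Z$, and draw an arrow from each point at time $t$ to all the points at time $t+1$ within unit distance of it. This is the rotation-invariant version of directed, or oriented, percolation in dimension $2+1$. Let $\mathcal C$ be the set of points that can be reached from a particle added at the origin, let $\theta_n(\lambda)$ be the probability that $\mathcal C$ reaches time $n$, and put
$$\chi(\lambda)=\E_\lambda[\#\mathcal C],\qquad \lambda_c=\sup\{\lambda:\chi(\lambda)<\infty\}.$$
Mean-field theory predicts that $\theta_n(\lambda_c)$ is of order $n^{-1}$ and that $\chi(\lambda)$ is of order $(\lambda_c-\lambda)^{-1}$. For sufficiently spread-out lattice models in more than four spatial dimensions these laws are theorems \cite{HHS07,NY93}. Below four dimensions they are expected to fail by a power. In two spatial dimensions, simulations give exponents close to $0.45$ and $1.6$ instead of $1$ and $1$ \cite{Hin00}, and this universality class has been observed in liquid crystals \cite{TKCS07}. Our main result establishes such a failure.

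\begin{theorem}\label{main}
There exist $a,c>0$ such that $\theta_n(\lambda_c)\geq c\,n^{-1+a}$ for every $n\geq1$. One can take $a=10^{-17}$.
\end{theorem}

\begin{corollary}\label{cor}
With the same $a$, there exists $c>0$ such that for all $\lambda<\lambda_c$ and $k\geq1$,
$$\chi(\lambda)\geq c\,(\lambda_c-\lambda)^{-1-a/2}\qquad\text{and}\qquad \E_{\lambda_c}[\#\mathcal C\wedge k]\geq c\,k^{1/2+a/4}.$$
\end{corollary}

The mean-field order of the last quantity is $k^{1/2}$. Bounds of mean-field order are classical for lattice percolation \cite{AB87,AN84}. Improvements by a power are known in dimension $1+1$, where planarity is available \cite{DTT18,DST89}. In higher dimensions the closest work is that of Sakai \cite{Sak02}. His hyperscaling inequalities, combined with the fact that clusters spread at most linearly, give exactly the mean-field order $1/n$ in dimension $2+1$. We are not aware of an earlier improvement by a power for a finite-range model in this dimension. Our proof needs a continuous group of symmetries, and it does not cover oriented percolation on $\Z^2\times\Z$.

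We argue as follows. If $\theta_n$ were close to $1/n$, a volume count would force critical paths to be nearly ballistic. It would also force the mean population to be subpolynomial, and this makes the past and the future of a well-chosen path almost independent. We show that no isotropic path has both properties: at most scales, its past and its future must share a new piece of information about its direction.

The principle that a hidden continuous parameter creates logarithmically growing information comes from statistics \cite{BNT01,CB90}. We use a version of it that requires no parametric model and no stationarity (Lemma \ref{triple} and Proposition \ref{info}). Playing the length of a curve against its straightness at many scales goes back to Aizenman and Burchard \cite{AB99}, and summing entropies along a random chain of nested intervals is in the spirit of the local entropy averages of \cite{HS12}.

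\bigskip
Section \ref{defs} contains the estimates on the model and the lemma on rotations. Theorem \ref{main} is proved in Section \ref{proof}. In Section \ref{extensions} we derive Corollary \ref{cor} and discuss what remains open.

\section{Definitions and preliminary estimates}\label{defs}

\subsection{Optimal paths}
We identify $\mathbb R^2$ with $\C$ and write $\D$ for the closed unit disc. Let $(\eta_t)_{t\in\Z}$ be independent Poisson processes of intensity $\lambda$ on $\C$. Set $\xi_0=\{0\}$ and
$$\xi_{t+1}=\{y\in\eta_{t+1}:|y-x|\leq1\text{ for some }x\in\xi_t\}.$$
With $m_n=\E[\#\xi_n]$ we have $\theta_n=\P(\xi_n\neq\varnothing)$ and $\chi=\sum_{n\geq0}m_n$. These quantities are nondecreasing in $\lambda$. Since $m_n\leq(\pi\lambda)^n$ we have $\lambda_c\geq1/\pi$. Moreover $\lambda_c<\infty$, because for large $\lambda$ the occupied squares of a grid of mesh $1/3$ contain a supercritical oriented site percolation. The threshold for survival is at least $\lambda_c$, so Theorem \ref{main} holds at that threshold too.

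A \emph{word} of length $n$ is an element $u=(u_1,\dots,u_n)$ of $\D^n$. It encodes the path $x_0=0$, $x_t=u_1+\dots+u_t$. Its \emph{displacement} is $\Delta(u)=x_n$ and its \emph{energy} is $\sum_t|u_t|^2$. The path is \emph{open} if $x_t\in\eta_t$ for $1\leq t\leq n$. An open path is \emph{optimal} if no open path with the same length and endpoints has smaller energy. Define
$$g_n(u)=\lambda^n\,\P\big(\text{the path of $u$ is optimal in the configuration }(\eta_t\cup\{x_t\})_{1\leq t\leq n}\big).$$

\begin{lemma}\label{weights}
The functions $g_n$ are invariant under $u\mapsto e^{i\varphi}u$ for every real $\varphi$. For all words $u,v$ of lengths $k,l$ and all Borel sets $E\subset\C$,
\begin{align}
g_{k+l}(uv)&\leq g_k(u)\,g_l(v),\label{sub}\\
\int_{\D^n}g_n(u)\mathbf 1_{\Delta(u)\in E}\,\mathrm du&=\E[\#(\xi_n\cap E)].\label{mass}
\end{align}
In particular $m_{k+l}\leq m_km_l$. At $\lambda=\lambda_c$ we have $m_n\geq1$ for every $n$.
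\end{lemma}

\proof
The invariance is that of the Poisson processes. If $uv$ is optimal, then so are its two parts, since a better part could be spliced in. The optimality of the first part depends only on $\eta_1,\dots,\eta_{k-1}$, and that of the second part only on $\eta_{k+1},\dots,\eta_{k+l-1}$. Independence and translation invariance give \eqref{sub}.

The difference between the energies of two distinct paths is a nonzero polynomial in the coordinates of their points. By the Mecke formula \cite[Chapter 4]{LP18}, distinct open paths therefore have distinct energies almost surely. So each point of $\xi_n$ is the endpoint of exactly one optimal path, and the Mecke formula gives \eqref{mass}.

Finally, the probability in the definition of $g_n$ is nonincreasing in $\lambda$, so $m_n(\lambda')\leq(\lambda'/\lambda)^nm_n(\lambda)$ for $\lambda'>\lambda$. If $m_n(\lambda_c)<1$, then $m_n(\lambda')<1$ for some $\lambda'>\lambda_c$. Submultiplicativity would give $\chi(\lambda')<\infty$, which is impossible.
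\endproof

\subsection{A volume estimate}
The next bound is the one behind the hyperscaling inequalities of \cite{Sak02}.

\begin{lemma}\label{volume}
If $n\geq2r+1$ and $E\subset\C$ has area $|E|$, then $\E[\#(\xi_n\cap E)]\leq\lambda|E|\,\theta_r^2$. In particular $m_n\leq\pi\lambda n^2\theta_r^2$.
\end{lemma}

\proof
By the Mecke formula, the expectation is $\lambda$ times the integral over $x\in E$ of the probability that the origin is connected to a point added at $(x,n)$. Such a connection requires a path going forward from the origin through $\eta_1,\dots,\eta_r$, and a path going backward from $(x,n)$ through $\eta_{n-1},\dots,\eta_{n-r}$. These two events are independent, and by time reversal each has probability $\theta_r$. For the last claim, note that $\xi_n\subset n\D$.
\endproof

\subsection{Rotations and common information}
We write $I(X;Y\mid Z)$ for conditional mutual information, with natural logarithms; see \cite{Gra11} for its properties on standard Borel spaces. We shall constantly use its nonnegativity and the chain rule
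$$I(X;Y,Y'\mid Z)=I(X;Y\mid Z)+I(X;Y'\mid Y,Z).$$
Pinsker's inequality shows that if $f$ is a complex function of $(X,Z)$ with $|f|\leq1$, then
\begin{equation}\label{pinsker}
\big\|\E[f\mid Y,Z]-\E[f\mid Z]\big\|_2^2\leq2\,I(X;Y\mid Z).
\end{equation}

If any two of three random variables are independent given the third, then their dependence is carried by a variable that each of them determines, a common part in the sense of G\'acs and K\"orner \cite{GK73}. The following lemma says that a continuously distributed direction cannot be shared in this way, even approximately.

\begin{lemma}\label{triple}
Let $X,Y$ be random words of the same fixed length. Assume that the law of $(X,Y)$ is absolutely continuous, that it is invariant under $(X,Y)\mapsto(e^{i\varphi}X,e^{i\varphi}Y)$ for every $\varphi$, and that the angle between $\Delta(X)$ and $\Delta(Y)$ is almost surely at most $\pi/6$. Then for every random variable $Z$,
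$$\Sigma:=I(X;Y\mid Z)+I(X;Z\mid Y)+I(Y;Z\mid X)\geq\frac1{2304}.$$
\end{lemma}

\proof
Let $U_1=\Delta(X)/|\Delta(X)|$ and $V_1=\Delta(Y)/|\Delta(Y)|$ be the two directions, let $S=(X/U_1,Y/V_1)$ be the pair of shapes, and let $W=U_1/V_1$. By rotation invariance, each of $U_1$ and $V_1$ is independent of $(S,W)$. By absolute continuity, the conditional law of $W$ given $S$ has a density on the circle. Hence $\kappa_q=\E[W^q\mid S]$ tends to $0$ almost surely as $q\to\infty$.

We have $|\kappa_1|\geq\cos(\pi/6)>5/6$. The inequality $1-\cos2x\leq4(1-\cos x)$, applied to $x=\arg(W^q)-\arg(\kappa_q)$, gives $1-|\kappa_{2q}|\leq4(1-|\kappa_q|)$. From now on let $q$ be the first power of $2$ such that $|\kappa_q|<5/6$. This is a function of $S$, and $\kappa=\kappa_q$ satisfies
$$1/3\leq|\kappa|\leq5/6.$$
Put $U=U_1^q$ and $V=V_1^q$, so that $\E[U\mid S,V_1]=\kappa V$ and $\E[V\mid S,U_1]=\bar\kappa U$.

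Let $\widehat U=\E[U\mid S,Z]$ and $\widehat V=\E[V\mid S,Z]$. By \eqref{pinsker} and the chain rule,
\begin{align*}
\big\|\E[U\mid S,Z,V_1]-\widehat U\big\|_2^2&\leq2I(U_1;V_1\mid S,Z)\leq2I(X;Y\mid Z),\\
\big\|\E[U\mid S,Z,V_1]-\kappa V\big\|_2^2&\leq2I(U_1;Z\mid S,V_1)\leq2I(X;Z\mid Y).
\end{align*}
Therefore $\|\widehat U-\kappa V\|_2\leq2\sqrt\Sigma$. Exchanging the roles of $X$ and $Y$ gives $\|\widehat V-\bar\kappa U\|_2\leq2\sqrt\Sigma$. Since $\widehat U$ is the best approximation of $U$ in $L^2$ by a function of $(S,Z)$,
$$\|U-\widehat U\|_2\leq\|U-\widehat V/\bar\kappa\|_2\leq6\sqrt\Sigma.$$
We conclude that
$$1=\|U\|_2\leq\|U-\widehat U\|_2+\|\widehat U-\kappa V\|_2+\|\kappa V\|_2\leq8\sqrt\Sigma+\tfrac56,$$
that is, $\sqrt\Sigma\geq1/48$.
\endproof

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Reduction to a statement on isotropic paths}
The heart of the proof is the following proposition, in which percolation plays no role.

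\begin{proposition}\label{info}
Let $L\geq1$, $N=5^L$ and $A\geq1$. Let $u$ be a random word of length $3N$ with an absolutely continuous law $\nu$ such that:
\begin{enumerate}
\item[(i)] $\nu$ is invariant under $u\mapsto e^{i\varphi}u$ for every $\varphi$;
\item[(ii)] $|u_{N+1}+\dots+u_{2N}|\geq N/A$ almost surely;
\item[(iii)] for every integer $s\in[N,2N]$ there is a product probability measure $\pi_s$ on $\D^s\times\D^{3N-s}$ with $\nu\leq A\pi_s$.
\end{enumerate}
Then $\log A\geq10^{-16}L$.
\end{proposition}

Let us first deduce Theorem \ref{main}. Take $\lambda=\lambda_c$ and $r\geq1$, and let $N$ be the smallest power of $5$ with $N\geq2r+1$, so that $N\leq15r$. Set
$$M=4\pi\lambda_cN^2\theta_r^2,\qquad \rho=NM^{-3/2}.$$
Lemmas \ref{weights} and \ref{volume} give $1\leq m_k\leq M$ for $N\leq k\leq2N$. Call a word of length $3N$ \emph{slow} if the displacement of its middle third has modulus less than $\rho$. By \eqref{sub}, \eqref{mass} and Lemma \ref{volume},
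$$\int_{\text{slow}}g_{3N}(u)\,\mathrm du\leq m_N^2\cdot\pi\lambda_c\rho^2\theta_r^2\leq\frac14.$$
Since $m_{3N}\geq1$, the remaining words have total weight at least $3/4$. Let $\nu$ be the probability measure proportional to $g_{3N}(u)\mathbf 1_{u\text{ not slow}}\,\mathrm du$, and let $A=2M^2$.

Condition (i) is clear, and (ii) holds because $\rho\geq N/A$. For (iii), let $\pi_s$ have density $(g_s/m_s)\otimes(g_{3N-s}/m_{3N-s})$. Then \eqref{sub} gives $\nu\leq\frac43m_sm_{3N-s}\,\pi_s\leq A\pi_s$. Proposition \ref{info} now yields
$$2M^2\geq N^{10^{-16}/\log5}\geq N^{4a},\qquad a=10^{-17}.$$
By the definition of $M$, this means that $\theta_r\geq cN^{-1+a}\geq c(15r)^{-1+a}$ for a constant $c>0$, as desired.

\bigskip
The rest of the section is devoted to Proposition \ref{info}. We set $\delta=10^{-8}$ and assume, for a contradiction, that
\begin{equation}\label{assump}
\log A\leq\delta^2L.
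\end{equation}
By absolute continuity, all nonempty subwords of $u$ have nonzero displacement almost surely.

\subsection{Choosing a point of the path}
We construct random nested intervals $J_0\supset J_1\supset\dots\supset J_L$, starting from $J_0=\{N+1,\dots,2N\}$. At \emph{level} $\ell\in\{1,\dots,L\}$, cut $J_{\ell-1}$ into five consecutive intervals of equal length. Let $B_1,\dots,B_5$ be the corresponding subwords of $u$, and set
$$z_i=\frac{5\Delta(B_i)}{\Delta(B_1)+\dots+\Delta(B_5)},\qquad\text{so that}\quad z_1+\dots+z_5=5.$$
The level is \emph{good} if $|z_i|<1+\delta$ for all $i$, and \emph{bad} otherwise. If it is good, choose $j=j_\ell$ uniformly in $\{1,\dots,5\}$, using fresh randomness. If it is bad, let $j$ be the smallest index maximizing $|z_j|$. In both cases $J_\ell$ is the $j$-th interval.

Let $R_\ell$ be the \emph{record} of the types (good or bad) and of the indices chosen at the first $\ell$ levels. It takes finitely many values and determines $J_0,\dots,J_\ell$. The choices made after level $\ell$ only look at the restriction of $u$ to $J_\ell$. Consequently,
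\begin{equation}\label{markov}
\text{given $R_\ell$ and $(u_t)_{t\in J_\ell}$, the record $R_L$ is independent of $u$.}
\end{equation}
Let $\beta_\ell$ be the probability that level $\ell$ is bad, and let $\beta=L^{-1}\sum_\ell\beta_\ell$.

\begin{lemma}\label{good}
At a good level, the angle between any two of $\Delta(B_1),\dots,\Delta(B_5)$ is at most $\pi/6$. Under \eqref{assump} we have $\beta\leq34\delta$, and $\iota:=I(u;R_L)$ satisfies $\iota\leq6\cdot10^{-6}L$.
\end{lemma}

\proof
At a good level, $\operatorname{Re}z_i>5-4(1+\delta)=1-4\delta$ for every $i$. Thus $\operatorname{Re}z_i/|z_i|\geq1-5\delta>\cos(\pi/12)$, which proves the first claim.

Let $v_\ell=|\sum_{t\in J_\ell}u_t|/\#J_\ell$ be the speed on $J_\ell$, so that $v_\ell=|z_j|v_{\ell-1}$. At a bad level, $\log|z_j|\geq\delta/2$. At a good level, the numbers $|z_i|$ are within $4\delta$ of $1$ and their average is at least $1$. Since $\log x\geq(x-1)-(x-1)^2$ for $x\geq1/2$, the average of $\log|z_j|$ over the uniform choice of $j$ is at least $-16\delta^2$. As $v_L\leq1$, and $v_0\geq1/A$ by (ii),
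$$\delta^2L\geq\log A\geq\E\big[\log(v_L/v_0)\big]\geq\Big(\frac{\beta\delta}2-16\delta^2\Big)L.$$
Hence $\beta\leq34\delta$.

By the chain rule, $\iota=\sum_\ell\iota_\ell$ with $\iota_\ell=I(u;R_\ell\mid R_{\ell-1})$. Given $R_{\ell-1}$ and the fact that level $\ell$ is good, the index $j_\ell$ is independent of $u$. Therefore $\iota_\ell\leq H(\beta_\ell)+\beta_\ell\log5$, where $H$ is the binary entropy function. By concavity, $\iota\leq(H(\beta)+\beta\log5)L$, and this is less than $6\cdot10^{-6}L$ because $\beta\leq3.4\cdot10^{-7}$.
\endproof

\subsection{Distributing the information among the levels}
Let $P_\ell$ be the part of $u$ that precedes $J_\ell$, and let $F_\ell$ be the part that follows it. With the notation of level $\ell$, write $B_{<j}=(B_i)_{i<j}$ and $B_{>j}=(B_i)_{i>j}$, so that
$$P_\ell=(P_{\ell-1},B_{<j}),\qquad F_\ell=(B_{>j},F_{\ell-1}).$$
We attach three nonnegative quantities to level $\ell$:
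\begin{align*}
a_\ell&=I(P_\ell;B_{>j}\mid B_j,R_\ell),\\
b_\ell&=I(F_\ell;B_{<j}\mid B_j,R_\ell),\\
c_\ell&=I(B_{<j};F_\ell\mid P_{\ell-1},R_\ell)+I(P_{\ell-1};B_{>j}\mid F_{\ell-1},R_\ell).
\end{align*}
The first two measure the failure of the Markov property across $B_j$. The third measures the information that is lost when the gap between past and future grows from $J_\ell$ to $J_{\ell-1}$.

\begin{lemma}\label{upper}
We have $\sum_{\ell=1}^L(a_\ell+b_\ell+c_\ell)\leq3\log A+4\iota$.
\end{lemma}

\proof
Write $J_L=\{T\}$, and split $u$ into $u^-=(u_1,\dots,u_T)$ and $u^+=(u_{T+1},\dots,u_{3N})$. Let $\nu_{R_L}$ be the conditional law of $u$ given $R_L$, and let $D(\cdot\|\cdot)$ denote relative entropy. The mutual information of a pair is at most the relative entropy of its law with respect to any product probability measure. So (iii) gives
\begin{equation}\label{total}
I(u^-;u^+\mid R_L)\leq\E\big[D(\nu_{R_L}\|\pi_T)\big]\leq\E\big[D(\nu_{R_L}\|\nu)\big]+\log A=\iota+\log A.
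\end{equation}

At level $\ell$, split $B_j$ into its part $B_j^-$ lying in $u^-$ and its part $B_j^+$ lying in $u^+$. The word $u^+$ starts with the words $B_{>j}$ of the levels $L,L-1,\dots,1$, in this order. Revealing them one at a time, we obtain
$$I(u^-;u^+\mid R_L)\geq\sum_{\ell=1}^LI(u^-;B_{>j}\mid B_j^+,R_L).$$
Since $u^-=(P_\ell,B_j^-)$, the $\ell$-th term is at least $I(P_\ell;B_{>j}\mid B_j,R_L)$, which equals $a_\ell$ by \eqref{markov}. Thus $\sum_\ell a_\ell\leq\iota+\log A$. Revealing instead $u_T$ and then the words $B_{<j}$, we get in the same way $\sum_\ell b_\ell\leq\iota+\log A$.

Now let $G_\ell=I(P_\ell;F_\ell\mid R_\ell)$. The chain rule gives
$$G_\ell=I(P_{\ell-1};F_{\ell-1}\mid R_\ell)+c_\ell$$
and
$$G_{\ell-1}\leq I(P_{\ell-1};F_{\ell-1},R_\ell\mid R_{\ell-1})\leq\iota_\ell+I(P_{\ell-1};F_{\ell-1}\mid R_\ell).$$
Hence $G_{\ell-1}+c_\ell\leq G_\ell+\iota_\ell$. By \eqref{total} we have $G_L\leq\iota+\log A$. All the $G_\ell$ are therefore finite, and summing over $\ell$ gives $\sum_\ell c_\ell\leq2\iota+\log A$.
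\endproof

\begin{lemma}\label{lower}
For every level $\ell$ we have $a_\ell+b_\ell+c_\ell\geq(1-\beta_\ell)/11520$.
\end{lemma}

\proof
Fix a value of $R_{\ell-1}$, and condition on this value and on level $\ell$ being good, assuming that this event has positive probability. Let $Q$ be the conditional law of $u$. It is absolutely continuous. It is also rotation invariant, by (i) and because the numbers $z_i$ are unchanged by rotations.

Under this conditioning the index $j$ is uniform and independent of $u$. So, for each of the five values of $j$, the law of $u$ given $R_\ell$ is the same law $Q$. Write $P=P_{\ell-1}$ and $F=F_{\ell-1}$, and let $I_Q$ denote information computed under $Q$. The contribution of our event to $a_\ell+b_\ell+c_\ell$ is its probability multiplied by $\frac15\sum_{j=1}^5\big(a(j)+b(j)+c(j)\big)$, where
\begin{align*}
a(j)&=I_Q(P,B_{<j};B_{>j}\mid B_j),\\
b(j)&=I_Q(B_{>j},F;B_{<j}\mid B_j),\\
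c(j)&=I_Q(B_{<j};B_{>j},F\mid P)+I_Q(P;B_{>j}\mid F).
\end{align*}
Take $X=B_2$, $Y=B_4$ and $Z=(P,F)$. By the chain rule,
\begin{align*}
I_Q(X;Y\mid Z)&\leq I_Q(X;Y,F\mid P)\leq c(3),\\
I_Q(Y;Z\mid X)&\leq I_Q(Y;P\mid X)+I_Q(X,Y;F\mid P)\leq a(2)+c(5),\\
I_Q(X;Z\mid Y)&\leq I_Q(X;F\mid Y)+I_Q(X,Y;P\mid F)\leq b(4)+c(1).
\end{align*}
By the first claim of Lemma \ref{good}, Lemma \ref{triple} applies under $Q$. The three left-hand sides thus add up to at least $1/2304$. Summing over the values of $R_{\ell-1}$ completes the proof, since $5\cdot2304=11520$.
\endproof

Combining Lemmas \ref{good}, \ref{upper} and \ref{lower} with \eqref{assump}, and dividing by $L$, we find
$$8\cdot10^{-5}<\frac{1-34\delta}{11520}\leq3\delta^2+4\cdot6\cdot10^{-6}<3\cdot10^{-5}.$$
This contradiction proves Proposition \ref{info}, and with it Theorem \ref{main}.\qed

\section{Extensions and comments}\label{extensions}

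\subsection{Susceptibility and volume}
We now prove Corollary \ref{cor}. For the first bound we use the relative entropy comparison of Dewan and Muirhead \cite{DM23}, see also \cite{Hut22}. For the second we use a recursion of the kind introduced by Kozma and Nachmias \cite{KN09}. Both steps rely on the following remark: if nonnegative numbers $(w_t)_{t\geq0}$ have $w_0=1$ and finite sum $w$, then $w_t\leq1/2$ for some $1\leq t\leq\lfloor2w\rfloor$. The constant $c>0$ may change from line to line.

\medskip
Let $h=\lambda_c-\lambda$ and $\chi=\chi(\lambda)$. Since $\chi\geq1$, we may assume that $h<1/2$. Given $\xi_0,\dots,\xi_t$, the set $\xi_{t+1}$ is a Poisson process on a region of area at most $\pi\#\xi_t$. The relative entropy per unit area of a Poisson process of intensity $\lambda$ with respect to one of intensity $\lambda_c$ is
$$\lambda\log(\lambda/\lambda_c)-\lambda+\lambda_c\leq h^2/\lambda_c\leq\pi h^2.$$
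So the law of $(\xi_0,\dots,\xi_n)$ at $\lambda$ has relative entropy at most $\pi^2h^2\chi$ with respect to its law at $\lambda_c$. Relative entropy dominates the squared $L^2$ distance between the square roots of the densities, whence
$$\sqrt{\theta_n(\lambda_c)}\leq\sqrt{\theta_n(\lambda)}+\pi h\sqrt\chi.$$
By the remark, $m_t(\lambda)\leq1/2$ for some $1\leq t\leq\lfloor2\chi\rfloor$. Take $p=\lceil2\log_2(1/h)\rceil$ and $n=p\lfloor2\chi\rfloor$. Then $\theta_n(\lambda)\leq m_{pt}(\lambda)\leq2^{-p}\leq h^2$, so that $\theta_n(\lambda_c)\leq(1+\pi)^2h^2\chi$. Theorem \ref{main} now gives
$$\chi^{2-a}\geq\frac{c\,h^{-2}}{\log(1/h)}.$$
The first bound follows because $2/(2-a)>1+a/2$.

\medskip
For the second bound, take $\lambda=\lambda_c$ and $k\geq2$, and put $V=\E[\#\mathcal C\wedge k]$. Let
$$w_t=\E\big[\#\xi_t\cdot\mathbf 1_{\#\xi_0+\dots+\#\xi_t<k}\big].$$
Then $w_0=1$ and $\sum_tw_t\leq V$, so $w_t\leq1/2$ for some $1\leq t\leq\lfloor2V\rfloor$. The Markov property at time $t$ and a union bound over the points of $\xi_t$ show that for all $n\geq0$,
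$$\theta_{t+n}\leq\P(\#\mathcal C\geq k)+w_t\theta_n\leq\frac Vk+\frac{\theta_n}2.$$
Iterating $p=\lceil\log_2k\rceil$ times gives $\theta_{pt}\leq2V/k+2^{-p}\leq3V/k$. Since $pt\leq2pV$, Theorem \ref{main} implies $V^{2-a}\geq ck/\log k$. This proves the second bound, because $1/(2-a)>1/2+a/4$.\qed

\subsection{Other models}
Rotations entered the proof through Lemma \ref{triple}, and that lemma has no analogue for a finite group. If $X$, $Y$ and $Z$ all point along the same random axis of $\Z^2$, and are independent given this direction, then the three conditional informations vanish. On the lattice, our argument therefore does not rule out paths that follow the axes over long ranges of scales.

\begin{quest}
Does Theorem \ref{main} hold for oriented percolation on $\Z^2\times\Z$, or for the contact process on $\Z^2$?
\end{quest}

The exponents should also be anomalous in dimension $3+1$. There the analogue of Lemma \ref{volume} shows that mean-field survival forces displacements of order $n^{2/3}$ only, whereas Proposition \ref{info} needs them to be almost linear.

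For unoriented percolation in $\mathbb R^3$, the hyperscaling inequalities \cite{Tas87} indicate that mean-field exponents would again force nearly ballistic paths. What is missing in that case is \eqref{sub}, because the optimality of the two parts of a path is no longer decided in disjoint regions.

\begin{quest}
Is the susceptibility exponent of the Poisson Boolean model in $\mathbb R^3$ strictly larger than $1$?
\end{quest}

\end{document}
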